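\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Uniqueness of tangent flows given by two planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider mean curvature flows of dimension and codimension at least three, with a tangent flow given by two multiplicity one planes in general position. We prove that this tangent flow is unique. The flow need not be Lagrangian, the planes may cross along a subspace of positive dimension, and nothing is assumed about the necks which may join them. In particular such pairs of planes are unique as tangent cones of area minimizing currents. We also show that every nearby self-shrinker is again a pair of planes. These results follow from a \L{}ojasiewicz inequality for varifolds, proved by comparing the Dirichlet energy of two oblique coordinate functions with a Jacobian.
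\end{abstract}

\maketitle

\section{Introduction}

A pair of planes is the simplest singular minimal cone of high codimension. We ask whether a mean curvature flow that resembles such a pair along one sequence of scales must resemble the same pair at all small scales. The question arises in two ways.

\begin{enumerate}
\item Pairs of planes are the tangent flows of \emph{neck pinches} in high codimension. Examples are due to Neves \cite{Neves} for surfaces and to Wood \cite{Wood} in higher dimensions. Products with $\R^k$ give examples where the planes cross along an axis. The \emph{uniqueness of tangent flows} is the first step in describing the flow near such a point.

\item For static flows, the question is the \emph{uniqueness of cylindrical tangent cones} of minimal submanifolds. Here one would like a statement at every point, rather than at almost every point.
\end{enumerate}

The obstacle is the same in both cases. Some pairs of planes are desingularised by the minimal necks of Lawlor \cite{Lawlor}. A small neck is almost invisible at unit scale, but it opens a gap in the singular set and it exerts a torque on the two sheets. For a general flow there is no classification of the necks that can occur, and they may themselves be singular.

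\subsection{Previous works}

The results closest to ours are of four kinds.

\begin{enumerate}
\item Uniqueness holds for smooth multiplicity one tangent flows that are compact \cite{Schulze}, round cylinders \cite{CM}, or asymptotically conical hypersurfaces \cite{CS}. For closed embedded surfaces in $\R^3$ it has recently been proved at the first singular time in general \cite{OpenAI}.

\item For \emph{Lagrangian} flows, Lotay-Schulze-Sz\'ekelyhidi \cite{LSS} treated two transverse planes in $\mathbb{C}^2$. Li-Sz\'ekelyhidi \cite{LS} extended this to special Lagrangian unions of transverse planes in $\mathbb{C}^2$, and to integrable special Lagrangian cones with smooth connected link in any dimension. These arguments depend on the Lagrangian angle and potential.

\item For general flows, Stolarski \cite{Stolarski} proved uniqueness of cones with smooth link when the mean curvature is bounded. Fang-Han \cite{FH1}\cite{FH2} need no curvature bound, and also treat cylinders. They assume strict Hardy stability, conditions on the kernel of the linearised operator, and a weighted stationary rigidity property of the cone.

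\item For minimal submanifolds, cones with smooth link are covered by Allard-Almgren \cite{AA} and Simon \cite{Simon83}. Simon's decay theory for cylinders \cite{Simon93} requires the singular set to have no gaps. Becker-Kahn \cite{BK} treated pairs of planes for two-valued graphs, and Collins-Li \cite{CL} and Li \cite{Li} treated classes of special Lagrangian cones with non-isolated singularities. See also Bi \cite{Bi} on minimal surfaces of density two at infinity.
\end{enumerate}

To our knowledge, without a Lagrangian, graphical, curvature or rigidity hypothesis, uniqueness has remained open for the pairs of planes that admit necks. For flows this is so even when the planes meet only at the origin.

\subsection{Main results}

Throughout the paper we work with $n$-dimensional objects in $\R^N$, and we assume the following.
\begin{enumerate}
\item The dimension and codimension satisfy $m:=\min\{n,N-n\}\geq 3$.
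\item $\bC_0$ is the union, with multiplicity one, of two $n$-planes in \emph{general position}: either they meet only at the origin, or they span $\R^N$. Equivalently, their intersection has dimension $k=n-m$.
\end{enumerate}
There is no condition on the angles between the planes, so $\bC_0$ need not be area minimizing.

An integral varifold is a \emph{mod 2 cycle} if the associated rectifiable chain mod 2 has no boundary. A Brakke flow is \emph{cyclic mod 2} if this holds at almost every time. This includes smooth properly immersed flows, and by White \cite{White} it passes to weak limits.

\begin{thm}\label{thm:main}
Let $(\mu_t)_{t\in(-1,0)}$ be an integral Brakke flow in a neighbourhood of $0\in\R^N$, which is cyclic mod 2 and has uniformly bounded mass. Suppose that one tangent flow at $(0,0)$ is given by $\bC_0$ for $t<0$. Then every tangent flow at $(0,0)$ is given by $\bC_0$ for $t<0$.
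\end{thm}

In particular this applies at the first singular time of any closed immersed submanifold. For static flows it gives the following.

\begin{cor}\label{cor:cones}
Let $V$ be a stationary integral varifold near $0\in\R^N$ which is a mod 2 cycle, for instance the varifold of an area minimizing integral current without boundary. If $\bC_0$ is a tangent cone of $V$ at $0$, then it is the only one.
\end{cor}

Both statements come from a \L{}ojasiewicz inequality for a single varifold, Theorem~\ref{thm:Loj} below. The same inequality shows that $\bC_0$ has no nontrivial deformations.

\begin{thm}\label{thm:gap}
Fix $\Lambda$. Let $V$ be an integral varifold in $\R^N$ which is a mod 2 cycle, has area ratios at most $\Lambda$, and satisfies the shrinker equation $H+X^\perp/2=0$. If $V$ is sufficiently close to $\bC_0$ as a measure, then $V$ is a pair of planes with multiplicity one.
\end{thm}

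\begin{remark}
Theorem~\ref{thm:gap} fails for $m=2$, as the minimal cones $\{z_1z_2=\epsilon z_3^2\}\subset\mathbb{C}^3$ show. We do not prove uniqueness when $m\leq 2$, when the planes are not in general position, or when they have higher multiplicity.
\end{remark}

\subsection{Outline of the proofs}

The strategy is taken from Li-Sz\'ekelyhidi \cite{LS}. They regard one time slice as an almost minimal submanifold, and analyse it by elliptic methods. Their key observation is that a nontrivial desingularisation cannot approach the cone faster than a Lawlor neck does, so a neck can always be detected from a larger scale. The result is a dichotomy: either the distance to the cone does not concentrate at the singular set, or a monotone quantity drops by a definite amount. We prove a quantitative form of this dichotomy with no Lagrangian structure.

In \cite{LS} the lower bound on the decay comes from the harmonicity of the Lagrangian potential. Our substitute is as follows. Let $P_1,P_2$ be the planes. Take linear functions $x_1,x_2$ which vanish on $P_2$ and are orthonormal on $P_1$. Complete them to a linear map $\ell:\R^N\to\R^n$ using $n-2$ \emph{orthogonal} coordinates of $P_1$. On any $n$-plane, the Jacobian $J$ of $\ell$ satisfies
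\[
\cD=\tfrac12\big(|\nabla x_1|^2+|\nabla x_2|^2\big)-J\geq 0,
\]
with equality on both $P_1$ and $P_2$. The integral of the first term is computed by the first variation formula. The integral of $J$ is bounded below, because $\ell$ has degree one mod 2. This resembles a calibration argument, with a Dirichlet energy in place of the area, which is why no angle condition appears. When $m\geq3$, finitely many such defects control the distance of the tangent plane from $\{P_1,P_2\}$.

Let $\delta$ be the Gaussian $L^2$ norm of $H+X^\perp/2$, and let $h$ be the Gaussian $L^2$ distance to the best fitting pair of planes. The argument above bounds the integral of the squared tilt by $C(\delta+h^2)$. This is the dichotomy: either the tilt is controlled by the height, or the Gaussian area is dissipating at a definite rate. The estimate confines the necks to a small set. We deduce that on compact sets the height is at most $C\delta^{(1+\theta)/2}$ in $L^2$.

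It remains to bound the Gaussian area in terms of the height. For this we use the vector field of Simon \cite{Simon93} which dilates the directions normal to the axis. It produces a term of favourable sign, and this term absorbs the part of the height lying far out along the axis. The passage from the resulting \L{}ojasiewicz inequality to uniqueness follows \cite{Simon83} and \cite{Schulze}.

\subsection{Organisation}
Section~\ref{sec:prelim} fixes the notation and states the \L{}ojasiewicz inequality. Section~\ref{sec:tilt} contains the tilt estimate. In Section~\ref{sec:nonconc} we prove non-concentration, both near the axis and at infinity, and deduce the inequality. The flow appears only in Section~\ref{sec:main}, where the main results are proved.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs of planes}

We identify a subspace with the orthogonal projection onto it, and use the Hilbert-Schmidt norm. If $T,P$ are $n$-planes and $e_1,\dots,e_n$ is an orthonormal basis of $P$, then
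\begin{equation}\label{eq:HS}
|T-P|^2=2\tr(TP^\perp)=2\sum_l|T^\perp e_l|^2,\qquad PTP=P+O(|T-P|^2).
\end{equation}

Let $\bC=P_1\cup P_2$ be a pair of planes close to $\bC_0$. It is again in general position. Write $S=P_1\cap P_2$ for its axis and $\Pi=S^\perp$, and for $X\in\R^N$ set
\[
r=|\Pi X|,\quad \xi_i=P_iX,\quad u_i=X-\xi_i,\quad d_i=|u_i|,\quad d=\min\{d_1,d_2\}.
\]
We write $A\lesssim B$ or $A=O(B)$ for a bound with a constant depending only on $\bC_0$, on the area ratio bound $\Lambda$ below, and on fixed exponents. We write $A\approx B$ when the bound holds both ways. Thus $r\approx d_1+d_2$.

Let $\chi_1$ be a fixed smooth function of $d_1/d_2$ with values in $[0,1]$, equal to $1$ when $d_1\leq d_2/2$ and to $0$ when $d_1\geq 2d_2$. Put $\chi_2=1-\chi_1$. Then $|D^j\chi_i|\lesssim r^{-j}$, and the derivatives of $\chi_i$ are supported in
\[
\cB=\{d_2/2\leq d_1\leq 2d_2\},\qquad\text{where } d\approx r.
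\]
The function
\[
U=\chi_1d_1^2+\chi_2d_2^2
\]
depends only on $\Pi X$, is homogeneous of degree two, and is of class $C^{1,1}$. It satisfies $U\approx d^2$ and $|DU|\lesssim d$.

\subsection{The \L{}ojasiewicz inequality}

Let $V$ be an integral $n$-varifold in the ball $B_R$, with weight measure $\mu$, approximate tangent plane $T$, and generalized mean curvature $H\in L^2(\mu)$. We write $D$ for ambient derivatives, $\nabla$ for tangential ones, and $Z^\perp=T^\perp Z$. Set
\[
\rho=(4\pi)^{-n/2}e^{-|X|^2/4},\qquad \av{f}=\int_{B_R} f\rho\,d\mu,\qquad F(V)=\av{1},
\]
and
\[
\phi=H+\tfrac12X^\perp,\qquad \delta=\av{|\phi|^2}^{1/2}+e^{-R}.
\]
A pair of planes has Gaussian area $2$. Let $S_0$ be the axis of $\bC_0$.

\begin{definition}\label{def:adm}
We call $V$ \emph{$\eta$-admissible} if
\begin{enumerate}
\item $2\eta^{-1}\leq R<\infty$ and $\delta\leq\eta$;
\item $V$ is a mod 2 cycle in $B_R$, and $\mu(B_s(X))\leq\Lambda s^n$ for all $X$ and $s$;
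\item in the region $\{|X|<\eta^{-1},\ \dist(X,S_0)>\eta\}$, $V$ is a smooth multiplicity one graph over $\bC_0$, of $C^1$ norm at most $\eta^2$.
\end{enumerate}
\end{definition}

\begin{thm}\label{thm:Loj}
Let $\theta=\frac1{10(n+1)}$. There are $\eta,C>0$, depending on $\bC_0$ and $\Lambda$, such that every $\eta$-admissible $V$ satisfies
\[
F(V)-2\leq C\delta^{1+\theta}.
\]
Moreover $\av{\dist(\cdot,\bC)^2}\leq C\delta$ for some pair of planes $\bC$ close to $\bC_0$.
\end{thm}

Until the end of Section~\ref{sec:nonconc}, $V$ is $\eta$-admissible with $\eta$ small. We choose $\bC=P_1\cup P_2$ to minimize
\[
h^2=\av{d^2}
\]
among all pairs of $n$-planes through the origin. By conditions (2) and (3), $h\to0$ and $\bC\to\bC_0$ as $\eta\to0$. Let $A_1=\{d_1\leq d_2\}$ and $A_2=\{d_2<d_1\}$. Keeping these sets fixed and moving the planes, the quantity $\sum_i\av{1_{A_i}d_i^2}$ is also minimized at $\bC$. Differentiating it gives
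\begin{equation}\label{eq:orth}
\av{1_{A_i}\,u_i\otimes\xi_i}=0,\qquad i=1,2.
\end{equation}

We measure the tilt by the function
\[
\vartheta^2=\min_{i=1,2}\Big(|T-P_i|^2+\frac{d_i^2}{r^2}\Big).
\]
Then $d\leq r\vartheta$ and $\vartheta\approx1$ on $\cB$. On $\{d_1\leq2d_2\}$, which contains the support of $\chi_1$, we have $d_1\lesssim d$ and $|T-P_1|\lesssim\vartheta$. The same holds with the indices exchanged. Most error terms will be bounded by a multiple of
\[
\varepsilon^2=h^2+\delta(h+\delta)^{1/2}.
\]
Note that $\delta\leq\varepsilon$ and $\varepsilon^2\lesssim h^2+\delta$.

\subsection{The first variation formula}

For a vector field $Z$ and a function $f$, define along $V$
\[
\dv_\rho Z=\tr(T\,DZ)-\tfrac12X\cdot Z,\qquad \cL f=\dv_\rho Df.
\]
Then
\begin{equation}\label{eq:green}
\dv_\rho(\psi Df-fD\psi)=\psi\cL f-f\cL\psi .
\end{equation}
Suppose that $Z$ is locally Lipschitz, is $C^1$ away from $S$, and satisfies $|Z|+|DZ|\lesssim e^{K|X|}$. We apply the first variation formula to $\rho Z$, cut off in $B_R\setminus B_{R-1}$. Since $H$ is perpendicular to $T$ almost everywhere \cite[Theorem 5.8]{Brakke}, we obtain
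\begin{equation}\label{eq:fv}
|\av{\dv_\rho Z}|\leq\delta\av{|Z^\perp|^2}^{1/2}+C\delta^{10}.
\end{equation}
The last term comes from the cutoff, because $e^{CR-R^2/8}\lesssim\delta^{10}$.

The area ratio bound gives $\mu(\{r<s\}\cap B_1(X))\lesssim s^m$ for $s\leq1$. As $m\geq3$, it follows that $\mu(S)=0$ and
\begin{equation}\label{eq:integrable}
\av{e^{K|X|}(1+r^{-5/2})}\lesssim1 .
\end{equation}

\section{The tilt of a time slice}\label{sec:tilt}

The goal of this section is the following estimate. It is important that the constant has no logarithmic loss.

\begin{prop}\label{prop:tilt}
$\av{\vartheta^2}\lesssim\delta+\varepsilon^2$.
\end{prop}

\subsection{Estimates away from the axis}

If we allow a weight vanishing on $S$, then the usual Caccioppoli argument applies.

\begin{lemma}\label{lem:cacc}
For any fixed $K\geq1$ we have $\av{r^2e^{Kr}\vartheta^2}\lesssim\varepsilon^2$. In particular $\av{e^{Kr}d^2}\lesssim\varepsilon^2$.
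\end{lemma}

\begin{proof}
Outside $\cB$ we have $U=d_i^2$ for some $i$, so $\tr(TD^2U)=|T-P_i|^2$. On $\cB$ we have $|D^2U|\lesssim1\lesssim d^2/r^2$. Together with $X\cdot DU=2U$ this gives
\[
\cL U\geq c\vartheta^2-C(1+r^{-2})U.
\]
The function $\psi=r^2e^{Kr}$ satisfies $-\cL\psi\geq\big(Kr/2-C(1+r^{-2})\big)\psi$. For $Z=\psi DU-UD\psi$, equation \eqref{eq:green} gives
\[
\dv_\rho Z\geq c\psi\vartheta^2+\psi U\big(Kr/2-C(1+r^{-2})\big)\geq c\psi\vartheta^2-Cd^2 .
\]
By the Cauchy-Schwarz inequality and \eqref{eq:integrable},
\[
\av{|Z|^2}\lesssim\av{e^{Cr}d^2}\leq h\av{e^{2Cr}d^2}^{1/2}\lesssim h.
\]
The lemma now follows from \eqref{eq:fv}.
\end{proof}

Next we compute some second moments. The area of $V$ is not known to be close to that of $\bC$ outside the graphical region, so we use the first variation to move the integral into that region.

\begin{lemma}\label{lem:moment}
Let $\lambda$ be a linear function of bounded norm which vanishes on $S$. Then
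\[
\av{\lambda^2}=\int_{\bC}\lambda^2\rho\,d\mathcal{H}^n+O(\varepsilon^2).
\]
\end{lemma}

\begin{proof}
We treat $\av{\chi_i\lambda^2}$ for each $i$. Write $\lambda(X)=\lambda(\xi_i)+\lambda(u_i)$. Clearly $\av{\chi_i\lambda(u_i)^2}\lesssim h^2$. Since $\chi_i=1_{A_i}$ outside $\cB$, and $|\lambda(\xi_i)|\lesssim r$, equation \eqref{eq:orth} gives
\[
|\av{\chi_i\lambda(\xi_i)\lambda(u_i)}|\lesssim\av{1_\cB\, r^2}\lesssim h^2 .
\]
So let $(t,e)\in\R\times\R^{n-1}$ be orthonormal coordinates on $P_i$ with $t=0$ on $S$, extended to $\R^N$ through $\xi_i$. Then $|t|\leq r$, and it suffices to show that $\av{\chi_it^2}=2+O(\varepsilon^2)$.

Choose a smooth even function $\beta_1(t)\geq0$ supported in $\{1<|t|<2\}$, and a smooth radial function $\beta_2(e)\geq0$ supported in $\{|e|<1\}$, each with Gaussian mean $1$. The function $t^2-2\beta_1$ is even and has Gaussian mean zero. Hence the solution of
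\[
b_1'-\tfrac t2b_1=t^2-2\beta_1,\qquad b_1(0)=0,
\]
satisfies $|b_1|\lesssim|t|^3$ and $|b_1'|\lesssim t^2$. In the same way, there is a radial vector field $b_2$ on $\R^{n-1}$, bounded in $C^1$, with $\dv b_2-\frac12e\cdot b_2=1-\beta_2$. The vector field $Y=b_1\partial_t+2\beta_1b_2$ on $P_i$ then has weighted divergence $t^2-2\beta_1\beta_2$, and satisfies $|Y|\lesssim|t|^3$ and $|DY|\lesssim t^2$.

Let $Z=\chi_iY(\xi_i)$. By \eqref{eq:HS} and the bound $|Y||D\chi_i|\lesssim r^21_\cB$,
\[
\dv_\rho Z=\chi_i(t^2-2\beta_1\beta_2)+O(r^2\vartheta^2),\qquad |Z^\perp|\lesssim r^3\vartheta .
\]
So \eqref{eq:fv} and Lemma~\ref{lem:cacc} give $\av{\chi_it^2}=2\av{\chi_i\beta_1\beta_2}+O(\varepsilon^2)$.

Fix a small constant $c>0$. The points with $d_i\geq c$ contribute $O(h^2)$ to the last integral. The remaining points of its support have $r\geq1$ and $|X|\leq3$, so they form a single graph over $P_i$, on which $\chi_i=1$. On this graph the area element is $1+O(\vartheta^2)$ and $\rho(X)=\rho(\xi_i)(1+O(d^2))$. Therefore $\av{\chi_i\beta_1\beta_2}=1+O(\varepsilon^2)$.
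\end{proof}

\subsection{Energy and Jacobian}

We call $x=(x_1,x_2)$ an \emph{oblique pair} if $x_1,x_2$ are linear functions on $\R^N$ which vanish on $P_2$, and whose restrictions to $P_1$ are orthonormal. Let $e=(e_3,\dots,e_n)$ complete these restrictions to orthonormal coordinates on $P_1$. We extend $e$ to $\R^N$ by the orthogonal projection onto $P_1$. Define $\ell=(x,e):\R^N\to\R^n$, and on any $n$-plane $T$ let
\[
J=|\nabla x_1\wedge\nabla x_2\wedge\nabla e_3\wedge\dots\wedge\nabla e_n|,\qquad
\cD_x(T)=\tfrac12|\nabla x|^2-J .
\]

\begin{lemma}\label{lem:algebra}
We always have $\cD_x\geq0$. There is a family of oblique pairs, of bounded number and bounded norm, such that for every $n$-plane $T$,
\[
\min_i|T-P_i|^2\lesssim\sum_x\cD_x(T).
\]
\end{lemma}

\begin{proof}
Let $v\in P_1$ be a unit vector with $x(v)=0$. We may choose $e_3(X)=v\cdot X$, and then $|\nabla e_3|\leq1-\frac12|v^\perp|^2$. All the $|\nabla e_l|$ are at most $1$, so Hadamard's inequality gives
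\begin{equation}\label{eq:hadamard}
\cD_x\geq\tfrac12\big(|\nabla x_1|-|\nabla x_2|\big)^2+\tfrac12|\nabla x_1||\nabla x_2|\,|v^\perp|^2 .
\end{equation}

Take an orthonormal basis $v_1,\dots,v_n$ of $P_1$ whose last $k$ vectors span $S$. For $j\leq m$, let $x_j$ be the linear function which vanishes on $P_2$ and on $(P_1+P_2)^\perp$, and has $x_j(v_l)=\delta_{jl}$. Let $z_\alpha$ be orthonormal coordinates on $(P_1+P_2)^\perp$. Our family consists of the pairs $(x_i,x_j)$ with $i<j$, and the pairs $(x_1+z_\alpha,x_2)$. Write $\cD$ for the sum of their defects, and $a=\max_j|\nabla x_j|$.

If some $|\nabla x_j|\leq a/2$, then $\cD\geq a^2/8$ by \eqref{eq:hadamard}. Otherwise we use that $m\geq3$: each $v_l$ is annihilated by some pair $(x_i,x_j)$, and so $\cD\geq a^2|v_l^\perp|^2/8$ for every $l$. In either case
\[
a^2|T-P_1|^2\lesssim\cD .
\]
The remaining pairs give $|\nabla z_\alpha|^2\lesssim a^2+\cD$. The $x_j$ and $z_\alpha$ form a basis of the annihilator of $P_2$, so $|T-P_2|^2\lesssim a^2+\cD$. It follows that $|T-P_1|^2|T-P_2|^2\lesssim\cD$. One of the two factors on the left is bounded below, which proves the lemma.
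\end{proof}

The next lemma is the only place where we use that $V$ is a mod 2 cycle.

\begin{lemma}\label{lem:degree}
For an oblique pair of bounded norm, $\av{J}\geq1-C\varepsilon^2$.
\end{lemma}

\begin{proof}
Let $\gamma=g\,dp$ be the Gaussian probability measure on $\R^n$, where $g(p)=(4\pi)^{-n/2}e^{-|p|^2/4}$. We first modify $\ell$ so that it collapses the outer part of the second sheet. Let $\zeta(r)$ be a smooth function with values in $[0,1]$, equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$. Define the Lipschitz map
\[
\tilde\ell=\big((1-\chi_2\zeta)x,\ e\big),
\]
and write $\tilde J$ for its Jacobian along $V$. Then $\tilde\ell$ agrees with $\ell$ to first order wherever $d_1\leq d_2/2$ or $r\leq1$. The set $\{d_1\geq2d_2,\ r\geq2\}$ is mapped into an $(n-2)$-dimensional subspace.

We compare the Gaussian weights on $\{d_1\leq3\}$. Since $x$ vanishes on $S$, we have $|x(\xi_1)|\leq r$. Also
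\[
|X|^2-|\ell|^2=d_1^2-2x(\xi_1)\cdot x(u_1)-|x(u_1)|^2.
\]
Hence on $\{d_1\leq3\}$,
\begin{equation}\label{eq:weights}
g(\ell)=\rho\,\big(1-\tfrac12x(\xi_1)\cdot x(u_1)+O(e^{Cr}d_1^2)\big),\qquad g(\tilde\ell)\lesssim e^{Cr}\rho .
\end{equation}
For the second bound, note that $r$ is bounded on the part of this set where $\tilde\ell\neq\ell$.

\smallskip
\noindent\textbf{Step 1: the image is almost everything.}
Let $w=\max\{d_1,|X|-R+4\}$. For $c\in(2,3)$, let $E_c\subset\R^n$ be the set of points with an odd number of $\tilde\ell$-preimages in $V\cap\{w<c\}$, counted with multiplicity. Then $E_c$ is the push-forward of the corresponding chain mod 2. Since $V$ is a cycle, for almost every $c$ the boundary of $E_c$ is the push-forward of the slice of $V$ at $w=c$ (see \cite[4.2.26]{Federer}).

A point of this slice satisfies at least one of the following:
\begin{itemize}
\item $d_1=c$ and $d_1\geq2d_2$. These points are mapped into an $(n-2)$-dimensional subspace, so they contribute no perimeter.
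\item $d_1=c$ and $d_1<2d_2$. Then $d\geq1$.
\item $|X|\geq R-2$.
\end{itemize}
By the coarea inequality, \eqref{eq:weights} and Lemma~\ref{lem:cacc}, we can therefore fix $c$ so that $E=E_c$ has Gaussian perimeter
\[
P_\gamma(E)\lesssim\av{e^{Cr}d^2}+\delta^{10}\lesssim\varepsilon^2 .
\]
The Gaussian isoperimetric inequality implies $\min\{\gamma(E),1-\gamma(E)\}\lesssim P_\gamma(E)$.

To see which term is small, consider the unit ball in $\R^n$ centred at $(L,0,\dots,0)$, for a large fixed $L$. Its preimages in $\{w<c\}$ have $|x|\geq L-1$, so $d_2>6$. They thus have $\tilde\ell=\ell$, and they lie in a bounded part of the graphical region, on the sheet close to $P_1$. On that sheet $\ell$ is $C^1$ close to an isometry, so each point of the ball has exactly one preimage. Hence $\gamma(E)$ is bounded below, and $\gamma(E)\geq1-C\varepsilon^2$ for small $\eta$. The area formula now gives
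\begin{equation}\label{eq:cover}
\int_{\{w<c\}}\tilde J\,g(\tilde\ell)\,d\mu\geq1-C\varepsilon^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 2: comparison with $\av{J}$.}
We split $\{w<c\}$ into three regions.

On $\Omega=\{w<c,\ d_1\leq d_2/2\}$ we have $\tilde J=J=1+O(\vartheta)$. By \eqref{eq:weights},
\[
\tilde Jg(\tilde\ell)=\rho\,\big(J-\tfrac12x(\xi_1)\cdot x(u_1)+O(e^{Cr}r^2\vartheta^2)\big).
\]
The middle term integrates to zero over $A_1$, by \eqref{eq:orth}. On $A_1\setminus\Omega$ we have either $d\approx r$, or $d\geq2$, or $|X|\geq R-2$. In the first two cases the middle term is $O((1+r)d^2)$. So its integral over $\Omega$ is $O(\varepsilon^2)$.

On the rest of $\{w<c\}$ we have $d_1>d_2/2$. There $r$ is bounded, $|x|\lesssim d$, and $|\nabla x|\lesssim|T-P_2|\lesssim\vartheta$. Where $r\leq1$ we have $\tilde J=J\lesssim\vartheta^2$ and $g(\tilde\ell)=\rho(1+O(r^2))$. Where $r>1$ we have $\tilde J\lesssim(|\nabla x|+|x|)^2\lesssim r^2\vartheta^2$. In both cases $\tilde Jg(\tilde\ell)\leq\rho(J+Cr^2\vartheta^2)$.

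By Lemma~\ref{lem:cacc}, the left side of \eqref{eq:cover} is thus at most $\av{J}+C\varepsilon^2$.
\end{proof}

\begin{cor}\label{cor:mintilt}
$\av{\min_i|T-P_i|^2}\lesssim\delta+\varepsilon^2$.
\end{cor}

\begin{proof}
Let $x$ be one of the pairs in Lemma~\ref{lem:algebra}. We apply \eqref{eq:fv} to $Z=x_1Dx_1+x_2Dx_2$, and then Lemma~\ref{lem:moment}. Since $\int_\bC|x|^2\rho=4$, we get
\[
\tfrac12\av{|\nabla x|^2}=\tfrac14\av{|x|^2}+O(\delta)=1+O(\delta+\varepsilon^2).
\]
By Lemma~\ref{lem:degree}, $\av{\cD_x}\lesssim\delta+\varepsilon^2$. Now sum over the pairs.
\end{proof}

\subsection{A Hardy inequality}

Corollary~\ref{cor:mintilt} does not say that $T$ is close to the plane \emph{nearest} to $X$. We obtain this from a Hardy inequality, which uses $m\geq3$ again.

\begin{proof}[Proof of Proposition~\ref{prop:tilt}]
Let $y=(y_1,\dots,y_m)$ be linear functions of bounded norm which vanish on $P_1$ and restrict to orthonormal coordinates on $P_2\cap S^\perp$. Then $|y|\lesssim d_1$ and $|y|^2+d_2^2\approx r^2$. Define
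\[
f=\frac{d_2^2}{|y|^2+d_2^2},\qquad Z_2=f\sum_jy_jDy_j .
\]
We have $f\approx d_2^2/r^2$ and $|Df|+r^{-1}|DZ_2|\lesssim d_2/r^2$. Also $|Z_2|\lesssim d$ and $|X\cdot Z_2|\lesssim d^2$. On any $n$-plane $T$,
\[
\tr(T\,DZ_2)=f|\nabla y|^2+\sum_jy_j\nabla f\cdot\nabla y_j .
\]
For $T=P_2$ this equals $f\big(m-2|y|^2/(|y|^2+d_2^2)\big)$, which is at least $f$. For general $T$ we also have $|\nabla y|\lesssim|T-P_1|$. This gives two lower bounds, both valid for every $T$:
\[
\tr(T\,DZ_2)\geq c\frac{d_2^2}{r^2}-C|T-P_2|\frac{d_2}{r},\qquad
\tr(T\,DZ_2)\geq-C|T-P_1|\frac{d_1}{r}.
\]
Define $Z_1$ by exchanging the roles of the planes, and let $Z=Z_1+Z_2$. At each point let $i$ be the index which minimizes $|T-P_i|$. Then
\[
\tr(T\,DZ)\geq c\frac{d_i^2}{r^2}-C|T-P_i|\frac{d_i}{r}\geq c'\vartheta^2-C'|T-P_i|^2 .
\]
By \eqref{eq:fv} we have $\av{\tr(T\,DZ)}\lesssim h^2+\delta h+\delta^{10}\lesssim\varepsilon^2$. The proposition follows from Corollary~\ref{cor:mintilt}.
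\end{proof}

\section{Non-concentration}\label{sec:nonconc}

In this section we write
\[
\sigma^2=\delta+h^2 .
\]
By Proposition~\ref{prop:tilt}, $\av{1_\cB}\lesssim\av{\vartheta^2}\lesssim\sigma^2$. We will show that on compact sets the height is smaller than $\sigma$ by a definite power.

\subsection{Near the axis}

\begin{lemma}\label{lem:L1}
Let $q=r^2+\sigma^{2/5}$. Then
\[
\av{d\,(|X|^2+q^{-5/4})}\lesssim\av{d}+\sigma^{11/10}.
\]
\end{lemma}

\begin{proof}
For small $\kappa>0$ let $G=\sum_i\chi_i(d_i^2+\kappa^2r^2)^{1/2}$. Each square root is a convex function, smooth away from $S$ and homogeneous of degree one. So, uniformly in $\kappa$,
\[
0\leq G\lesssim r,\qquad|DG|\lesssim1,\qquad\cL G\geq-\tfrac12G-Cr^{-1}1_\cB .
\]
Let $\psi=1+|X|^2+q^{-1/4}$. We have $\cL|X|^2=2n-|X|^2$. Since $\tr(T\Pi)\geq m\geq3$ for every $n$-plane $T$,
\[
\tr(TD^2q^{-1/4})\leq\big(-\tfrac m2+\tfrac54\big)q^{-5/4}\leq-\tfrac14q^{-5/4}.
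\]
Together with $X\cdot Dq^{-1/4}\geq-\frac12q^{-1/4}$, this gives
\[
-\cL\psi-\tfrac12\psi\geq\tfrac12|X|^2+\tfrac18q^{-5/4}-C .
\]

We apply \eqref{eq:fv} to $Z=\psi DG-GD\psi$, which satisfies $|Z|\lesssim\sigma^{-1/10}(1+|X|^2)$. This field is not Lipschitz at $S$, but cutting it off at $r\approx s$ causes an error $O(s^{m-1})$, which tends to zero. Using \eqref{eq:green} and letting $\kappa\to0$, we obtain
\[
\av{d\,(|X|^2+q^{-5/4})}\lesssim\av{d}+\sigma^{-1/10}\Big(\av{1_\cB\,r^{-1}(1+|X|^2)}+\delta\Big).
\]
By H\"older's inequality and \eqref{eq:integrable}, the integral over $\cB$ is $O(\av{1_\cB}^{3/5})=O(\sigma^{6/5})$. Finally $\delta\leq\sigma^2$.
\end{proof}

\begin{prop}\label{prop:L1}
If $\eta$ is sufficiently small, then $\av{d}\lesssim\sigma^{11/10}$.
\end{prop}

\begin{proof}
Suppose not. Then there are $\eta_j$-admissible varifolds $V_j$, with $\eta_j\to0$, such that $a_j=\av{d}$ satisfies $a_j/\sigma_j^{11/10}\to\infty$. In particular $\delta_j/a_j\to0$. The best fitting planes converge to those of $\bC_0$, and we identify them by rotations tending to the identity.

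On compact subsets of $P_i\setminus S$, the varifold $V_j$ is the graph of a normal vector valued function $v_{i,j}$, whose $C^1$ norm tends to zero. In terms of the induced metric $g_{ab}$, this function satisfies
\[
\big|g^{ab}\partial_a\partial_bv_{i,j}-\tfrac12\xi\cdot\partial v_{i,j}+\tfrac12v_{i,j}\big|\lesssim|\phi| .
\]
Here $g^{ab}$ tends uniformly to the identity. By interior $W^{2,2}$ estimates, a subsequence of $v_{i,j}/a_j$ converges in $L^1_{loc}(P_i\setminus S)$ to a solution $v_i$ of
\begin{equation}\label{eq:lin}
\Delta v_i-\tfrac12\xi\cdot\partial v_i+\tfrac12v_i=0 .
\end{equation}

By Lemma~\ref{lem:L1}, $\av{d(|X|^2+q^{-5/4})}\lesssim a_j$. So $a_j^{-1}d\,(1+|X|)\rho$ concentrates neither at $S$ nor at infinity. We can therefore pass to the limit in the definition of $a_j$ and in \eqref{eq:orth}. With Fatou's lemma, we get
\[
\sum_i\int_{P_i}|v_i|\rho=1,\qquad\int_{P_i}v_i\otimes\xi\,\rho=0,\qquad
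\int_{P_i}|v_i|\,(|\xi|^2+r^{-5/2})\rho<\infty .
\]
The last bound lets us cut off test functions near $S$, so \eqref{eq:lin} holds weakly on all of $P_i$.

Let $\nu=v_i\rho$. Then $\Delta\nu+\frac12\dv(\xi\nu)+\frac12\nu=0$. Taking Fourier transforms, we find that $e^{|p|^2}\hat\nu(p)$ is homogeneous of degree one. This function is $C^1$, and its derivative at $0$ vanishes because $\int\nu\otimes\xi=0$. Hence $\nu=0$ for both values of $i$, a contradiction.
\end{proof}

\begin{cor}\label{cor:local}
For any fixed $R_0\geq1$, and sufficiently small $\eta$,
\[
\av{1_{B_{R_0}}d^2}^{1/2}\leq C(R_0)\,\sigma^{1+\theta}.
\]
\end{cor}

\begin{proof}
The Michael-Simon inequality \cite[Theorem 18.6]{SimonGMT} states that
\[
\|f\|_{L^{n/(n-1)}(\mu)}\lesssim\int(|\nabla f|+|H||f|)\,d\mu
\]
for compactly supported $C^1$ functions $f$. We apply it to $U$ times a cutoff function. Since $|\nabla U|\lesssim d\vartheta$ and $|H|\leq|\phi|+|X|$, we obtain
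\[
\|d\|^2_{L^{2n/(n-1)}(B_{R_0})}\leq C(R_0)(h\sigma+h^2+\delta h)\leq C(R_0)\sigma^2 .
\]
Now use $\|d\|_{L^2}\leq\|d\|_{L^1}^{1/(n+1)}\|d\|_{L^{2n/(n-1)}}^{n/(n+1)}$ on $B_{R_0}$, together with Proposition~\ref{prop:L1}.
\end{proof}

\subsection{Near infinity}

Let
\[
\alpha^2=\tr(ST^\perp)
\]
be the tilt in the directions of the axis. Since $S$ lies in both planes, $\alpha\lesssim\vartheta$. The next lemma shows that $\alpha$ controls the height at infinity, and also that it can only lower the Gaussian area.

\begin{lemma}\label{lem:tail}
We have
\begin{align}
\av{|X|^2d^2}&\lesssim\varepsilon^2+\av{\alpha^2},\label{eq:tail}\\
m\big(F(V)-2\big)+\av{\alpha^2}&\lesssim\varepsilon^2 .\label{eq:excess}
\end{align}
\end{lemma}

\begin{proof}
Let $s=X-\Pi X$ and $Z=Us$. Since $DU$ is orthogonal to $S$,
\[
\dv_\rho Z=U\tr(TS)-DU\cdot s^\perp-\tfrac12U|s|^2\leq Cd^2+Cd\,|s|\alpha-c\,d^2|s|^2 .
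\]
Also $\av{|Z|^2}\lesssim h$ by the Cauchy-Schwarz inequality. So \eqref{eq:fv} gives $\av{|s|^2d^2}\lesssim\varepsilon^2+\av{\alpha^2}$. Lemma~\ref{lem:cacc} gives $\av{r^2d^2}\lesssim\varepsilon^2$, and \eqref{eq:tail} follows.

Next take $Z=\Pi X$. Then $\dv_\rho Z=m+\alpha^2-\frac12r^2$ and $|Z^\perp|\lesssim r\vartheta$. By \eqref{eq:fv} and Lemma~\ref{lem:cacc},
\[
mF(V)+\av{\alpha^2}=\tfrac12\av{r^2}+O(\varepsilon^2).
\]
Lemma~\ref{lem:moment}, applied to orthonormal coordinates on $S^\perp$, gives $\av{r^2}=4m+O(\varepsilon^2)$. This proves \eqref{eq:excess}.
\end{proof}

\subsection{Proof of the \L{}ojasiewicz inequality}

\begin{proof}[Proof of Theorem~\ref{thm:Loj}]
Let $b^2=\av{1_{B_{R_0}}d^2}$, with $R_0$ to be chosen. By \eqref{eq:tail},
\[
h^2\leq b^2+CR_0^{-2}\big(\varepsilon^2+\av{\alpha^2}\big).
\]
For large $R_0$ it follows that
\begin{equation}\label{eq:absorb}
\varepsilon^2\leq2b^2+2\delta(h+\delta)^{1/2}+CR_0^{-2}\av{\alpha^2},
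\end{equation}
where $C$ does not depend on $R_0$.

We use this twice. Proposition~\ref{prop:tilt} gives $\av{\alpha^2}\lesssim\delta+\varepsilon^2$, so for large $R_0$ we get $\varepsilon^2\lesssim b^2+\delta$. Hence
\begin{equation}\label{eq:sigmab}
\sigma^2\lesssim b^2+\delta .
\end{equation}
We also substitute \eqref{eq:absorb} in \eqref{eq:excess}. For large $R_0$ the term $CR_0^{-2}\av{\alpha^2}$ is absorbed on the left, and
\begin{equation}\label{eq:Fb}
F(V)-2\lesssim b^2+\delta(h+\delta)^{1/2}.
\end{equation}

Now fix $R_0$, depending only on $\bC_0$ and $\Lambda$. Corollary~\ref{cor:local} gives $b^2\lesssim\sigma^{2+2\theta}$. Since $\sigma\to0$ as $\eta\to0$, inequality \eqref{eq:sigmab} shows that $\sigma^2\lesssim\delta$ for small $\eta$. Thus $h^2\lesssim\delta$ and $b^2\lesssim\delta^{1+\theta}$. Finally \eqref{eq:Fb} gives
\[
F(V)-2\lesssim\delta^{1+\theta}+\delta^{5/4}\lesssim\delta^{1+\theta}.\qedhere
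\]
\end{proof}

\section{Proof of the main results}\label{sec:main}

We use Brakke's regularity theorem \cite{Brakke}\cite{KT}\cite{Tonegawa} in the following form. If integral Brakke flows converge, on an open subset of spacetime, to a static plane of multiplicity one, then on each compact subset they are eventually smooth single graphs, and the convergence is smooth.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a dilation we may assume that the flow is defined in $B_2$. By the localized form of Huisken's monotonicity formula \cite{Huisken}, its area ratios in $B_1$ are bounded by some $\Lambda$ for $t$ near $0$. Let $\tilde\mu_\tau$ be the rescaled flow, that is, $\mu_{-e^{-\tau}}$ dilated by the factor $e^{\tau/2}$. For compactly supported $C^2$ functions $f(X,\tau)\geq0$, Brakke's inequality reads
\begin{equation}\label{eq:brakke}
\int f\rho\,d\tilde\mu_\tau\bigg|_{\tau_1}^{\tau_2}\leq\int_{\tau_1}^{\tau_2}\!\!\int\big(\partial_\tau f+Df\cdot\phi-f|\phi|^2\big)\rho\,d\tilde\mu_\tau\,d\tau .
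\end{equation}
For almost every $\tau$, the restriction of $\tilde\mu_\tau$ to the ball of radius $R=\tau/2$ is an integral varifold $V_\tau$, which is a mod 2 cycle and has $H\in L^2$. Write $\delta(\tau)$ for the corresponding value of $\delta$.

\smallskip
\noindent\textbf{Step 1: dissipation controls the motion.}
Let $\zeta$ be a smooth cutoff function supported in $B_1$ and equal to $1$ on $B_{1/2}$. Set $\zeta_\tau(X)=\zeta(e^{-\tau/2}X)$ and
\[
E(\tau)=\int\zeta_\tau\rho\,d\tilde\mu_\tau-2+e^{-\tau}.
\]
In \eqref{eq:brakke}, the terms involving derivatives of $\zeta_\tau$ can be absorbed up to an error $O(e^{-2\tau})$. So for large $\tau_1<\tau_2$,
\begin{equation}\label{eq:diss}
E(\tau_1)-E(\tau_2)\geq\tfrac14\int_{\tau_1}^{\tau_2}\delta^2\,d\tau .
\end{equation}
Since $\bC_0$ is a tangent flow, $E$ decreases to $0$. In particular $E(\tau)\gtrsim e^{-\tau}$.

Let $f\in C_c^\infty(\R^N)$ with $0\leq f\leq1$. Applying \eqref{eq:brakke} to both $f$ and $\zeta_\tau-f$, we find for large $\tau_1<\tau_2$ that
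\begin{equation}\label{eq:move}
\bigg|\int f\rho\,d\tilde\mu_{\tau_2}-\int f\rho\,d\tilde\mu_{\tau_1}\bigg|\leq C_f\bigg(\int_{\tau_1}^{\tau_2}\delta\,d\tau+E(\tau_1)\bigg).
\end{equation}
By \eqref{eq:diss}, the right side tends to zero as $\tau_1\to\infty$ if $\tau_2-\tau_1$ stays bounded.

\smallskip
\noindent\textbf{Step 2: the inequality along the flow.}
Fix a metric $\dist$ inducing weak convergence on measures with area ratios at most $\Lambda$. We apply it to the $\tilde\mu_\tau$ restricted to $B_{e^{\tau/2}}$. Let $\eta$ be as in Theorem~\ref{thm:Loj}.

Suppose that $\tau_j\to\infty$ and $\tilde\mu_{\tau_j}\to\bC_0$. By Step 1, $\tilde\mu_{\tau_j+s}\to\bC_0$ for all $|s|\leq1$. By Brakke's theorem the convergence is smooth away from $S_0$. Hence there is $\kappa>0$ such that condition (3) of Definition~\ref{def:adm} holds whenever $\tau$ is large and $\dist(\tilde\mu_\tau,\bC_0)\leq\kappa$.

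For almost every such $\tau$, either $V_\tau$ is $\eta$-admissible or $\delta(\tau)>\eta$. Moreover $E$ is bounded, and $E(\tau)\leq F(V_\tau)-2+C\delta(\tau)^2$. So in both cases
\[
E(\tau)\leq C\delta(\tau)^{1+\theta}.
\]
Suppose that $\dist(\tilde\mu_\tau,\bC_0)\leq\kappa$ on an interval $[\tau_1,\tau_2)$, with $\tau_1$ large. Since $E$ is monotone, \eqref{eq:diss} gives
\begin{equation}\label{eq:length}
\int_{\tau_1}^{\tau_2}\delta\,d\tau\leq C\int_{\tau_1}^{\tau_2}E^{-\frac1{1+\theta}}\delta^2\,d\tau\leq C'E(\tau_1)^{\frac\theta{1+\theta}} .
\end{equation}

\smallskip
\noindent\textbf{Step 3: convergence.}
Suppose that $\tilde\mu_\tau$ does not converge to $\bC_0$. After decreasing $\kappa$, we may assume that $\dist(\tilde\mu_\tau,\bC_0)>\kappa$ at arbitrarily large times. Choose $\tau_j\to\infty$ with $\tilde\mu_{\tau_j}\to\bC_0$. Let $\tau_j'$ be the infimum of the times after $\tau_j$ at which the distance exceeds $\kappa$, and pick such a time $\tau_j''\in[\tau_j',\tau_j'+1]$.

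We use \eqref{eq:length} on $[\tau_j,\tau_j')$ and \eqref{eq:diss} on $[\tau_j',\tau_j'']$. They show that $\int_{\tau_j}^{\tau_j''}\delta\,d\tau\to0$. Then \eqref{eq:move} implies $\tilde\mu_{\tau_j''}\to\bC_0$, which is a contradiction. So $\tilde\mu_\tau\to\bC_0$ as $\tau\to\infty$.
\end{proof}

Corollary~\ref{cor:cones} is the special case of a static flow, whose tangent flows are given by the tangent cones of the varifold.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\eta$ be as in Theorem~\ref{thm:Loj}. The mean curvature of $V$ is locally bounded, so Allard's theorem shows that condition (3) of Definition~\ref{def:adm} holds once $V$ is close enough to $\bC_0$. The restriction of $V$ to $B_R$ is then $\eta$-admissible for all large $R$, with $\delta=e^{-R}$. Theorem~\ref{thm:Loj} gives pairs of planes $\bC_R$ close to $\bC_0$ with
\[
\int_{B_R}\dist(\cdot,\bC_R)^2\rho\,d\mu\leq Ce^{-R}.
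\]
Letting $R\to\infty$ along a subsequence, we find that $V$ is supported on a pair of planes $P_1\cup P_2$ in general position. The multiplicity is constant on each of the connected sets $P_i\setminus S$, by the constancy theorem, and it equals one in the graphical region. Hence $V$ is $P_1\cup P_2$ with multiplicity one.
\end{proof}

\end{document}
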